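# Margulis spacetimes with Anosov linear part are handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d$ be odd. We prove that every proper affine action of a finitely generated free group on $\mathbb R^{d+1,d}$ with Anosov linear part in $SO(d+1,d)$ has quotient diffeomorphic to an open handlebody. For $d\ge3$, the topology of the quotient was previously known only for specially constructed actions. More generally, we prove tameness for all torsion-free hyperbolic groups acting in this way. We also show that for every odd $d\geq 3$ some Anosov free groups have no proper affine deformation, in contrast with Drumm's theorem for $d=1$.

## 1. Introduction

Throughout, $d$ is an odd positive integer, $V=\mathbb R^{d+1,d}$ has quadratic form $Q(v)=\langle v,v\rangle$, and $G=SO(d+1,d)$. Fix an orthogonal splitting $V=S\oplus T$ with $S$ positive definite and $T$ negative definite. We use the Euclidean norm $|s+t|^2=Q(s)-Q(t)$. The singular values $\sigma_1\ge\dots\ge\sigma_{2d+1}$ of an element of $G$ satisfy $\sigma_{d+1}=1$.

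Let $\Gamma$ be an infinite word hyperbolic group, with word length $|\gamma|$. We call $\rho:\Gamma\to G$ **Anosov** if there are $c,a>0$ such that
$$\sigma_d(\rho(\gamma))\ge ce^{a|\gamma|}\qquad(\gamma\in\Gamma).$$
By [KLP, BPS], this is the usual Anosov condition [GW] for the stabilizer of a maximal isotropic subspace.

An **affine deformation** of $\rho$ is an action $\gamma\cdot v=\rho(\gamma)v+u(\gamma)$, where $u:\Gamma\to V$ is a cocycle. It is **proper** if it is properly discontinuous. We write $H_r$ for the boundary connected sum of $r$ copies of $S^1\times D^{2d}$.

### Previous results

For $d=1$, Drumm [D] showed that every finitely generated free discrete subgroup of $SO(2,1)$ has a proper affine deformation. Choi–Goldman [CG] and Danciger–Guéritaud–Kassel [DGK] proved that, when the linear part is convex cocompact (that is, Anosov), every proper deformation has handlebody quotient. Choi–Drumm–Goldman [CDG] extended this to groups with parabolics.

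For $d\ge3$, the following was known.

* Abels–Margulis–Soifer [AMS] constructed proper actions of free groups.
* Smilga [Sm] proved that a Schottky subgroup of $G$ with sufficiently contracting generators has *some* nonempty open set of proper deformations whose quotients are homeomorphic to handlebodies.
* Burelle and Žager Korenjak [BZ], following [Z], showed that every *positive* Anosov representation of a free group has proper deformations. They obtained handlebodies for the deformations built from overfilling arc systems.
* Ghosh–Treib [GT], extending Goldman–Labourie–Margulis [GLM], characterized the proper deformations of Anosov representations dynamically.

The tameness of arbitrary proper deformations is raised in the introduction of [BZ] and left open there, even for positive linear parts.

### New results

**Theorem A.** *Let $\Gamma$ be free of rank $r\ge1$ and let $\rho:\Gamma\to SO(d+1,d)$ be Anosov. For every proper affine deformation of $\rho$, the quotient $V/\Gamma$ is diffeomorphic to the interior of $H_r$.*

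Smilga's groups are Anosov, by the cone criterion of [BPS, §5] applied to the cones of [Sm, §3]. So are the representations of [BZ]. Theorem A therefore strengthens both handlebody theorems. It needs neither strong contraction nor positivity, it covers all proper cocycles, and it gives a diffeomorphism.

**Corollary.** *Any two actions of $\Gamma$ on $V$ as in Theorem A are smoothly conjugate. For any free basis of $\Gamma$, each has a fundamental domain bounded by $2r$ disjoint, smooth, properly embedded copies of $\mathbb R^{2d}$, paired by the basis elements.*

Tameness holds beyond free groups.

**Theorem B.** *Let $\Gamma$ be an infinite torsion-free hyperbolic group and let $\rho:\Gamma\to SO(d+1,d)$ be Anosov. For every proper affine deformation of $\rho$ there is an explicit open subset $\Omega$ of the sphere of directions of $V$ such that $\Gamma$ acts freely, properly and cocompactly on $V\cup\Omega$. Thus $V/\Gamma$ is the interior of a compact real projective manifold with totally geodesic boundary $\Omega/\Gamma$.*

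The existence statements of [D], [Sm] and [BZ], on the other hand, do not extend to all Anosov free groups.

**Theorem C.** *For every odd $d\ge3$ and every $r\ge2$, some Anosov representation of the free group of rank $r$ into $SO(d+1,d)$ has no proper affine deformation.*

We make no claim about non-Anosov linear parts.

### Methods and credit

The idea of a projective compactification is that of [CG] for $d=1$. The wings used to define $\Omega$ come from [AMS, Sm]. Domains of this kind for the linear action on the sphere were studied by Stecker–Treib [ST] and Burelle–Treib [BT]. Lemma 2 is a form of one direction of the properness criterion of [GLM, GT], which we reprove.

In high dimensions, a compact manifold homotopy equivalent to a graph need not be a handlebody, since its boundary may have a larger fundamental group. The main step from Theorem B to Theorem A is to show that $\Omega$ is simply connected for $d\geq3$. We prove that its spacelike part is a product and then apply Poincaré duality.

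## 2. Preliminaries

### Wings

Let $\mathcal L$ be the space of maximal isotropic subspaces of $V$. Each $L\in\mathcal L$ is the graph of an isometric embedding $T\to S$. Fix orientations of $S$ and $T\oplus\mathbb R$. The embedding extends uniquely to an orientation-preserving isometry $F_L:T\oplus\mathbb R\to S$. In particular $\mathcal L\cong SO(d+1)$ is connected.

Put $n_L=F_L(0,1)$, so that $L^\perp=L\oplus\mathbb Rn_L$. The **wing** of $L$ is
$$W(L)=L+\mathbb R_{\ge0}n_L=\{F_L(t,s)+t:\ t\in T,\ s\ge0\}.$$
It varies continuously with $L$, lies in $\{Q\ge0\}$, and meets $S$ in $\mathbb R_{\ge0}n_L$.

We have $gW(L)=W(gL)$ for $g\in G$. This follows from the definition for $g\in S(O(S)\times O(T))$, and by continuity for $g$ in the identity component. These two subgroups generate $G$.

**Lemma 1** ([AMS, Sm]). *If $L\cap L'=0$, then $W(L)\cap W(L')=0$.*

*Proof.* A common nonzero vector gives $F_L(t,s)=F_{L'}(t,s')$ with $s,s'\ge0$. Comparing norms gives $s=s'$, so $F_L^{-1}F_{L'}\in SO(d+1)$ has a nonzero fixed vector. Since $d+1$ is even, its fixed space has even dimension. It therefore meets $T$ nontrivially, and $L\cap L'\ne0$. ∎

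If $L\cap L'=0$, then $V=L\oplus(L^\perp\cap L'^\perp)\oplus L'$, and the middle summand is a positive line. Let $\nu(L,L')$ be the vector of this line with $Q=1$ that lies in $W(L')$. The map $\nu$ is continuous and equivariant. By Lemma 1 and the definition,
$$\nu(L',L)=-\nu(L,L'),\qquad \nu(L,L')\equiv n_{L'}\pmod{L'}.\tag{1}$$

### Anosov representations

Put $|v|_\gamma=|\rho(\gamma)^{-1}v|$, and note that $|\langle v,w\rangle|\le|v|_\gamma|w|_\gamma$. We use two standard properties of an Anosov representation; see [GW], [BPS] and [GT, §3].

**(A1)** There is a continuous equivariant map $\xi:\partial\Gamma\to\mathcal L$ with $\xi(x)\cap\xi(y)=0$ for $x\ne y$. If $\gamma$ has infinite order, with attracting and repelling points $\gamma^\pm$, then $\xi(\gamma^+)$ is the attracting $d$-plane of $\rho(\gamma)$.

**(A2)** There are $C,a>0$ such that, for every geodesic ray $(\gamma_k)$ in $\Gamma$ with endpoint $y$,
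$$|v|_{\gamma_k}\le Ce^{-a(k-j)}|v|_{\gamma_j}\qquad(v\in\xi(y),\ j\le k).$$

Write $\nu(x,y)=\nu(\xi(x),\xi(y))$ and $\nu(\gamma)=\nu(\gamma^-,\gamma^+)$. The **Margulis invariant** of an element of infinite order is
$$\alpha_u(\gamma)=\langle u(\gamma),\nu(\gamma)\rangle.$$
It is linear in $u$. Since $\rho(\gamma)$ fixes $\nu(\gamma)$, it vanishes on coboundaries and satisfies $\alpha_u(\gamma^m)=m\alpha_u(\gamma)$ for $m>0$.

### Hyperbolic groups

We use the following standard facts; see [BH, III.H].

* If $\gamma_m\to y$ and $\gamma_m^{-1}\to x$, with $x,y\in\partial\Gamma$, then $\gamma_mb\to y$ for every $b\in\partial\Gamma\setminus\{x\}$.
* A set of pairs of distinct boundary points is relatively compact in the space of such pairs if and only if the corresponding geodesics pass within bounded distance of $1$.
* If two sequences in $\Gamma\cup\partial\Gamma$ converge to the same boundary point, their Gromov products at $1$ tend to infinity.

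We also fix $\delta>0$ such that
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta\tag{2}$$
for $o\in\Gamma$ and $x,y,z\in\Gamma\cup\partial\Gamma$, and such that
$$(\gamma'|y)_\gamma\ge |\gamma^{-1}\gamma'|-\delta,\qquad(\gamma|y)_{\gamma'}\le\delta\tag{3}$$
whenever $\gamma'$ lies on a geodesic ray from $\gamma$ to $y$.

## 3. Drift along geodesics

**Lemma 2.** *Let $u$ be a proper affine deformation of an Anosov representation. There are $C>0$ and $\varepsilon\in\{\pm1\}$ with the following property. For every geodesic $(\gamma_k)_{k\in\mathbb Z}$, going from $x$ to $y$, there are points $p_k\in V$ and numbers $h_k$ such that*
$$|\gamma_k^{-1}\cdot p_k|\le C,\qquad p_k-p_j=(h_k-h_j)\,\nu(x,y).$$
*Moreover $\varepsilon(h_k-h_j)\to+\infty$ as $k-j\to+\infty$, uniformly over all geodesics. Finally, $\varepsilon\alpha_u(\gamma)>0$ for every $\gamma$ of infinite order.*

*Proof.* Put
$$\nu=\nu(x,y),\quad o_k=\gamma_k\cdot0,\quad h_k=\langle o_k,\nu\rangle,\quad w_k=o_{k+1}-o_k,\quad |\cdot|_k=|\cdot|_{\gamma_k}.$$
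Decompose $w_k=w_k^-+(h_{k+1}-h_k)\nu+w_k^+$, with $w_k^-\in\xi(x)$ and $w_k^+\in\xi(y)$.

The numbers $|w_k|_k=|u(\gamma_k^{-1}\gamma_{k+1})|$ are uniformly bounded. The pairs $(\gamma_k^{-1}x,\gamma_k^{-1}y)$ lie in a fixed compact set of distinct pairs. Hence $|w_k^\pm|_k$, $|\nu|_k$ and $|h_{k+1}-h_k|$ are all bounded by a uniform constant $D$.

Define
$$p_k=o_k-\sum_{j<k}w_j^++\sum_{j\ge k}w_j^-.$$
By (A2), applied in both directions along the geodesic, the series converge and $|\gamma_k^{-1}\cdot p_k|=|p_k-o_k|_k$ is bounded by a uniform constant $C$. Also $p_{k+1}-p_k=(h_{k+1}-h_k)\nu$.

If $|h_k-h_j|\le R$, then both $\gamma_k^{-1}\cdot p_k$ and $\gamma_j^{-1}\cdot p_k$ lie in the ball of radius $C+DR$. By properness, $\gamma_j^{-1}\gamma_k$ belongs to a finite set depending only on $R$. Thus $|h_k-h_j|\to\infty$ uniformly as $k-j\to\infty$.

Choose $N$ such that $|h_k-h_j|>D$ whenever $k-j\ge N$. In this range, changing $j$ or $k$ by one cannot change the sign of $h_k-h_j$. So each geodesic has a well-defined sign.

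This sign depends only on the forward endpoint. Indeed, let $(\gamma'_k)$ be another geodesic ending at $y$, and use primes for its data. For $k\ge0$,
$$h'_k-h_k=\langle o'_k-o_k,\nu'\rangle+\langle o_0,\nu'-\nu\rangle+\sum_{j=0}^{k-1}\langle w_j,\nu'-\nu\rangle.$$
The first term is bounded because $\gamma_k$ and $\gamma'_k$ stay at bounded distance. The sum is bounded by (A2), because $\nu'-\nu\in\xi(y)$ by (1). So the two signs agree; call their value $\varepsilon(y)$.

By (1), reversing a geodesic replaces $h_k$ by $-h_{-k}$, which preserves the sign. Thus $\varepsilon(x)=\varepsilon(y)$ for all $x\ne y$, and the sign is a constant $\varepsilon$.

Finally, the powers $\gamma^m$ stay at bounded distance from a geodesic going from $\gamma^-$ to $\gamma^+$. Hence $m\alpha_u(\gamma)=h_{k(m)}+O(1)$ with $k(m)\to+\infty$, which gives $\varepsilon\alpha_u(\gamma)>0$. ∎

## 4. Proof of Theorem B

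Conjugating the action by $-\mathrm{Id}$ replaces $u$ by $-u$. We may therefore assume $\varepsilon=+1$.

Write $\mathbb S(E)$ for the sphere of rays in a vector space $E$. Consider the closed ball
$$\mathbb D=\{[v:t]\in\mathbb S(V\oplus\mathbb R):t\ge0\}=V\cup\mathbb S(V).$$
The affine action extends smoothly to it by $\gamma[v:t]=[\rho(\gamma)v+tu(\gamma):t]$.

For $y\in\partial\Gamma$, let $W_y\subset\mathbb S(V)$ be the set of rays in $W(\xi(y))$. These closed $d$-dimensional hemispheres are pairwise disjoint, and they depend continuously and equivariantly on $y$. Put
$$K=\bigcup_{y\in\partial\Gamma}W_y,\qquad\Omega=\mathbb S(V)\setminus K,\qquad X=\mathbb D\setminus K=V\cup\Omega.$$
The set $K$ is compact, so $X$ is a smooth manifold with boundary $\Omega$.

**Lemma 3.** *Suppose $\gamma_m\to y$ and $\gamma_m^{-1}\to x$, with $x,y\in\partial\Gamma$. If $z_m\to z\notin W_x$ and $\gamma_mz_m\to z'$ in $\mathbb D$, then $z'\in W_y$.*

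*Proof.* Choose boundary points $a\ne y$ and $b\ne x$. Then $b_m=\gamma_mb\to y$ and $a_m=\gamma_m^{-1}a\to x$.

For large $m$, take a geodesic from $a$ to $b_m$. It passes uniformly close to $1$, because $(a,b_m)\to(a,y)$. It also passes uniformly close to $\gamma_m$, because $(a_m,b)\to(x,b)$. For large $m$ it passes near $1$ first, since otherwise a subsequence of $\gamma_m$ would converge to $a$.

Put $g_m=\rho(\gamma_m)$ and $\nu_m=\nu(a,b_m)=g_m\nu(a_m,b)$. Lemma 2 provides bounded sequences $p_m,q_m\in V$ with
$$\gamma_m\cdot q_m=p_m+\tau_m\nu_m,\qquad\tau_m\to+\infty.$$
By (A2),
$$\|g_m|_{\xi(a_m)}\|\to0,\qquad\|g_m^{-1}|_{\xi(b_m)}\|\to0.\tag{4}$$

Represent $z_m$ by a unit vector $(v_m,t_m)$, and write
$$v_m=t_mq_m+v_m^-+s_m\nu(a_m,b)+v_m^+,\qquad v_m^-\in\xi(a_m),\quad v_m^+\in\xi(b).$$
The splittings converge, so all components are bounded. Pass to a subsequence along which $t_m\to t$, $s_m\to s$ and $v_m^\pm\to v^\pm$. Since $W(\xi(x))=\xi(x)-\mathbb R_{\ge0}\nu(x,b)$ and $z\notin W_x$, we have $t>0$, or $v^+\ne0$, or $s>0$.

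The ray $\gamma_mz_m$ is represented by
$$\big(t_mp_m+g_mv_m^-+(s_m+t_m\tau_m)\nu_m+g_mv_m^+,\ t_m\big)=(w_m,0)+e_m,$$
where
$$w_m=\max(s_m+t_m\tau_m,0)\,\nu_m+g_mv_m^+\in W(\xi(b_m)).$$
The remainder $e_m$ is bounded, because $s_m+t_m\tau_m$ is bounded below.

If $t>0$ or $v^+\ne0$, then $|w_m|\to\infty$, by (4) and the convergence of the splittings. Otherwise $t=0$ and $s>0$. In that case $e_m\to0$, while $|w_m|$ is bounded away from zero. In both cases $z'=\lim[w_m:0]\in W_y$. ∎

**Properness.** If the action on $X$ were not proper, there would be distinct elements $\gamma_m$ and points $z_m\to z\in X$ with $\gamma_mz_m\to z'\in X$. After passing to a subsequence, this contradicts Lemma 3. The action is also free, since $\Gamma$ is torsion-free.

**Cocompactness.** Fix a metric on $\mathbb D$. For each $z\in\mathbb D$, choose $\beta(z)\in\partial\Gamma$ so that $W_{\beta(z)}$ contains a point of $K$ nearest to $z$. The wings are disjoint and vary continuously, so $z_m\to z\in W_y$ implies $\beta(z_m)\to y$.

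Fix an integer $N>8\delta$. By compactness and equivariance of the wings, there is $\eta>0$ such that
$$\operatorname{dist}(z,K)<\eta,\quad g\in\Gamma,\quad |g|\le N\quad\Longrightarrow\quad(\beta(gz)\,|\,g\beta(z))_1\ge N.\tag{5}$$
We claim that every orbit in $X$ meets the compact set $\{\operatorname{dist}(\cdot,K)\ge\eta\}$.

Suppose that the orbit of $z\in X$ does not. Put $y_\gamma=\gamma\beta(\gamma^{-1}z)$. By (5),
$$(y_\gamma|y_{\gamma'})_{\gamma'}\ge N\qquad\text{whenever }|\gamma^{-1}\gamma'|\le N.\tag{6}$$
Consider the set
$$A=\{\gamma\in\Gamma:(1|y_\gamma)_\gamma\le3\delta\},$$
which contains $1$.

The set $A$ is finite. Otherwise it contains a sequence with $\gamma_m^{-1}\to y\in\partial\Gamma$ along which $\gamma_m$ and $\gamma_m^{-1}z$ also converge. Lemma 3 gives $\beta(\gamma_m^{-1}z)\to y$. Hence
$$(1|y_{\gamma_m})_{\gamma_m}=(\gamma_m^{-1}|\beta(\gamma_m^{-1}z))_1\to\infty,$$
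contrary to the definition of $A$.

Take $\gamma\in A$ of maximal length. Let $\gamma'$ be the point at distance $N$ from $\gamma$ on a geodesic ray from $\gamma$ to $y_\gamma$. By (2) and (3),
$$3\delta\ge(1|y_\gamma)_\gamma\ge\min\{(1|\gamma')_\gamma,\ N-\delta\}-\delta,$$
so $(1|\gamma')_\gamma\le4\delta$. Consequently
$$|\gamma'|\ge|\gamma|+N-8\delta>|\gamma|,\qquad(\gamma|1)_{\gamma'}\ge N-4\delta>3\delta.$$
Using (3) and then (2) twice, we get
$$\delta\ge(\gamma|y_\gamma)_{\gamma'}\ge\min\{(\gamma|1)_{\gamma'},\ (1|y_{\gamma'})_{\gamma'},\ (y_{\gamma'}|y_\gamma)_{\gamma'}\}-2\delta.$$
The first entry exceeds $3\delta$, and so does the third, by (6). The second is therefore at most $3\delta$. Thus $\gamma'\in A$, contradicting maximality.

Hence $\overline M=X/\Gamma$ is a compact manifold with interior $V/\Gamma$ and boundary $\Omega/\Gamma$. The action is projective and $\Omega$ lies in a hyperplane. This proves Theorem B. ∎

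## 5. Proof of Theorem A

Now let $\Gamma$ be free of rank $r$. If $d=1$, then $\overline M$ is a compact orientable irreducible $3$-manifold with free fundamental group, hence a handlebody [H, Ch. 5]. Assume from now on that $d\ge3$.

Let $\Omega_{>0}$, $\Omega_{\ge0}$, $\Omega_0$ and $\Omega_{\le0}$ be the subsets of $\Omega$ defined by the sign of $Q$. The set $\Omega_0$ is a smooth hypersurface, and it is the common boundary of $\Omega_{\ge0}$ and $\Omega_{\le0}$.

**Lemma 4.** *Let $F=\Omega\cap\mathbb S(S)$. Then $F$ is a nonempty connected $d$-manifold, and $\Omega_{>0}$ is diffeomorphic to $F\times T$.*

*Proof.* Each $W_y$ meets $\mathbb S(S)\cong S^d$ in exactly one point. So $F$ is the complement in $S^d$ of a homeomorphic copy of $\partial\Gamma$. This compact set is totally disconnected, so $F$ is nonempty and connected by Alexander duality.

The space of negative definite $d$-planes in $V$ is contractible, and $\Gamma$ acts freely and properly on $\Omega$. Hence there is a smooth equivariant family $p\mapsto T_p$ of such planes, indexed by $p\in\Omega$. Let $|\cdot|_p$ be the Euclidean norm obtained from $Q$ by changing its sign on $T_p$.

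At each $p\in\Omega$, use the round metric on $\mathbb S(V)$ determined by $|\cdot|_p$. This defines a $\Gamma$-invariant Riemannian metric $\|\cdot\|$ on $\Omega$. It is complete, because $\Omega/\Gamma$ is compact.

Identify $\Omega_{>0}$ with an open subset of the hyperboloid $\{Q=1\}$, whose tangent space at $p$ is $p^\perp$. Let $\pi_T:V\to T$ be the projection along $S$. For $w\in T_p$, put
$$\hat w=w-\langle w,p\rangle p\in p^\perp.$$
The vectors $\hat w$ and $w$ have the same image in the tangent space of $\mathbb S(V)$. Since $|p|_p^2\ge Q(p)=1$, we get $\|\hat w\|\le|w|_p$. On the other hand,
$$|\pi_T\hat w|^2\ge-Q(\hat w)=-Q(w)+\langle w,p\rangle^2\ge|w|_p^2.$$
Thus $w\mapsto\pi_T\hat w$ is an isomorphism $T_p\to T$. Inverting it, we obtain for each $t\in T$ a smooth vector field $Z_t$ on $\Omega_{>0}$, linear in $t$, with
$$\pi_TZ_t=t,\qquad\|Z_t\|\le|t|.$$

These vector fields are complete. On a bounded time interval an integral curve has finite length, so it stays in a compact subset of $\Omega$. Its projection to $T$ is bounded, so it also stays in a compact subset of the hyperboloid. It therefore stays in a compact subset of $\Omega_{>0}$.

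Let $\Phi_t$ be the time-one map of $Z_t$. The fibre of $\pi_T:\Omega_{>0}\to T$ over $0$ is $F$. Hence $(p,t)\mapsto\Phi_t(p)$ is a diffeomorphism $F\times T\to\Omega_{>0}$, with inverse $q\mapsto(\Phi_{-\pi_Tq}(q),\pi_Tq)$. ∎

**Lemma 5.** *The domain $\Omega$ is connected and simply connected.*

*Proof.* By Theorem B and Lemma 4, $Y=\Omega_{\ge0}/\Gamma$ is a compact connected orientable $2d$-manifold with boundary $\Omega_0/\Gamma$. Its cover $\Omega_{\ge0}$ is homotopy equivalent to the $d$-manifold $F$.

For any local coefficient system $\mathcal M$ on $Y$, consider the Cartan–Leray spectral sequence
$$H^i\big(\Gamma;H^j(\Omega_{\ge0};\mathcal M)\big)\Longrightarrow H^{i+j}(Y;\mathcal M).$$
Its terms vanish for $j>d$. They also vanish for $i>1$, because $\Gamma$ is free. Hence $H^k(Y;\mathcal M)=0$ for $k>d+1$. As $d\ge3$, this includes $k=2d-1$ and $k=2d$.

Let $\widetilde Y$ be the universal cover of $Y$. Poincaré–Lefschetz duality with coefficients in $\mathbb Z[\pi_1Y]$ gives
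$$H_i(\widetilde Y,\partial\widetilde Y;\mathbb Z)\cong H^{2d-i}(Y;\mathbb Z[\pi_1Y])=0\qquad(i=0,1).$$
So $\partial\widetilde Y$ is nonempty and connected. Since $\widetilde Y$ is also the universal cover of $\Omega_{\ge0}$, it follows that $\Omega_0$ is nonempty and connected, and that
$$\pi_1(\Omega_0)\to\pi_1(\Omega_{\ge0})\quad\text{is surjective.}\tag{7}$$

The wings lie in $\{Q\ge0\}$. So the interior of $\Omega_{\le0}$ is the whole set of negative rays, which is diffeomorphic to $S^{d-1}\times\mathbb R^{d+1}$. Thus $\Omega_{\le0}$ is connected and simply connected. The lemma now follows from (7) and van Kampen's theorem. ∎

We use the smooth $s$-cobordism theorem: a compact connected $h$-cobordism of dimension at least $6$ with zero Whitehead torsion is a product [M]. We also use that the Whitehead group of a free group vanishes [St].

The manifold $X$ is contractible, so $\overline M$ is aspherical with fundamental group $\Gamma$. It is orientable, of dimension $2d+1\ge7$. By Lemma 5, its boundary is connected and $\pi_1(\partial\overline M)\to\pi_1(\overline M)$ is an isomorphism.

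Fix a free basis of $\Gamma$. In the interior of $\overline M$, attach to a small ball $r$ disjoint embedded $1$-handles representing this basis. After rounding corners we get a submanifold $H\cong H_r$ whose inclusion in $\overline M$ is a homotopy equivalence. Put $B=\overline M\setminus\operatorname{int}H$.

The map $\pi_1(\partial H)\to\pi_1(H)$ is an isomorphism. By van Kampen's theorem, so is $\pi_1(B)\to\pi_1(\overline M)$. Hence the inclusions of both boundary components of $B$ induce isomorphisms on $\pi_1$. By excision,
$$H_*(B,\partial H;\mathbb Z\Gamma)=H_*(\overline M,H;\mathbb Z\Gamma)=0,$$
so $\partial H\hookrightarrow B$ is a homotopy equivalence. By duality,
$$H_i(B,\partial\overline M;\mathbb Z\Gamma)\cong H^{2d+1-i}(B,\partial H;\mathbb Z\Gamma)=0,$$
so $\partial\overline M\hookrightarrow B$ is one too.

Thus $B$ is an $h$-cobordism with free fundamental group, and $B\cong\partial H\times[0,1]$. It follows that $\overline M\cong H_r$. This proves Theorem A. ∎

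*Proof of the Corollary.* The diffeomorphism just constructed carries the chosen basis to the standard basis of $\pi_1(H_r)$. For $d=1$ the same can be arranged, since handle slides, flips and permutations realize every automorphism of $\pi_1(H_r)$. Lifting these diffeomorphisms to universal covers gives the conjugacy. Cutting $\operatorname{int}H_r$ along the cocores of its handles gives the fundamental domain. ∎

## 6. Proof of Theorem C

We construct an Anosov representation of
$$\Delta=\langle\iota,\tau\mid\iota^2=\tau^3=1\rangle$$
in $SO(4,3)$ whose first cohomology is spanned by a cocycle with Margulis invariants of both signs. We then pass to free subgroups and to higher dimensions. In Steps 1–4, $j$ and $k$ denote signs $\pm1$.

**Step 1: the representation.** Write $V=\mathbb R^3\oplus(\mathbb R^3)^*\oplus\mathbb Rf$. The first two summands are isotropic and paired by duality, with dual bases $b_i$ and $b_i^*$. The vector $f$ is orthogonal to both, and $Q(f)=1$. Thus $SL_3(\mathbb R)\subset SO(4,3)$. Put
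$$U=\operatorname{span}(b_1,b_3^*),\qquad U'=\operatorname{span}(b_3,b_1^*),\qquad E=\operatorname{span}(b_2,f,b_2^*).$$
Set $c_+=b_2$ and $c_-=b_2^*$, and define $e,h$ by $c_j=(e+jh)/\sqrt2$. Then $e,f,h$ is an orthogonal basis of $E$, with $Q(e)=1$ and $Q(h)=-1$.

For parameters $\kappa,\lambda>1$, define three elements of $SO(4,3)$.

* $I$ exchanges $b_1\leftrightarrow b_3$, $b_1^*\leftrightarrow b_3^*$ and $e\leftrightarrow f$, and sends $h$ to $-h$.
* $R\in SL_3(\mathbb R)$ is the cyclic permutation $b_1\mapsto b_3\mapsto b_2-\kappa b_3\mapsto b_1$.
* $A$ acts by $\lambda$ on $U$, by $1$ on $E$, and by $\lambda^{-1}$ on $U'$.

Set $\rho(\iota)=I$ and $\rho(\tau)=A^{-1}RA$. For $g_j=\iota\tau^j$, we have $\rho(g_j)=AIR^jA$.

**Step 2: cohomology.** The fixed space of $R$ is spanned by
$$f,\qquad b_1+b_2+(1-\kappa)b_3,\qquad b_1^*+(1+\kappa)b_2^*+b_3^*.$$
For fixed $\kappa$, the fixed space of $\rho(\tau)$ therefore converges to $U'\oplus\mathbb Rf$ as $\lambda\to\infty$. The fixed space of $I$ is spanned by $b_1+b_3$, $b_1^*+b_3^*$ and $e+f$. So for large $\lambda$,
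$$V=\operatorname{Fix}\rho(\tau)+\operatorname{Fix}\rho(\iota)+\mathbb Rh.\tag{8}$$

In any affine deformation, the finite-order elements $\tau$ and $\iota$ each have a fixed point. By (8), these points can be chosen to differ by a multiple of $h$. Move the origin to the fixed point of $\tau$. We conclude that every cocycle is cohomologous to a multiple of the cocycle $u_0$ given by
$$u_0(\tau)=0,\qquad u_0(\iota)=h.$$

**Step 3: the Anosov property.** Direct calculation gives:

| $v$ | $Rv$ | $R^{-1}v$ |
|---|---|---|
| $b_1$ | $b_3$ | $b_2-\kappa b_3$ |
| $b_3^*$ | $b_2^*-\kappa b_1^*$ | $b_1^*-\kappa^2b_2^*-\kappa b_3^*$ |
| $b_2$ | $b_1+\kappa b_2-\kappa^2b_3$ | $\kappa b_1+b_3$ |
| $b_2^*$ | $b_1^*$ | $\kappa b_2^*+b_3^*$ |

Let $\omega=b_1\wedge b_3^*$. As $\lambda\to\infty$, the operator $\lambda^{-2}\Lambda^3A$ converges to the coordinate projection $P$ of $\Lambda^3V$ onto $\omega\wedge E$. The table gives, for $x\in E$,
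$$P\,\Lambda^3(IR^j)(\omega\wedge x)=-\omega\wedge ID_jx,$$
where
$$D_jc_j=\kappa^2c_j,\qquad D_jf=\kappa f,\qquad D_jc_{-j}=c_{-j}.$$

We can therefore choose $\lambda=\lambda(\kappa)$ so large that (8) holds and, as $\kappa\to\infty$,
$$-\kappa^{-2}\lambda^{-4}\Lambda^3\rho(g_j)\longrightarrow\Pi_j.$$
Here $\Pi_j$ is the rank-one operator defined by
$$\Pi_j=\Pi_jP,\qquad\Pi_j(\omega\wedge x)=\langle x,c_{-j}\rangle\,\omega\wedge Ic_j.$$

Since $\langle Ic_j,c_k\rangle=jk/2\ne0$, neither of the two image lines lies in either kernel. Take small closed balls $B_j\subset\mathbb P(\Lambda^3V)$ centred at $[\omega\wedge Ic_j]$ and disjoint from both kernels. For large $\kappa$, the element $g_j$ maps $B_+\cup B_-$ into the interior of $B_j$.

We now use the criterion of Bochi–Gourmelon [BG]. Suppose finitely many invertible matrices map a nonempty compact subset of projective space into its interior, and that this subset misses a hyperplane. Then $\sigma_1/\sigma_2$ grows uniformly exponentially along all products of these matrices.

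For $g\in SO(4,3)$ we have $(\sigma_1/\sigma_2)(\Lambda^3g)=\sigma_3(g)$. Every element of $\Delta$ has the form $\tau^ag\iota^b$, with $g$ a possibly empty positive word in $g_+,g_-$. Hence $\rho$ is Anosov for large $\kappa$.

**Step 4: opposite signs.** Let $g$ be a positive word beginning with $g_j$ and ending with $g_k$. It maps $B_j$ into itself, so its attracting line in $\Lambda^3V$ lies in $B_j$. The balls can be taken arbitrarily small. Thus, as $\kappa\to\infty$,
$$\xi(g^+)\longrightarrow L_j:=U\oplus\mathbb R(f-jh).$$
The element $\iota g^{-1}\iota$ is a positive word beginning with $g_{-k}$. Hence
$$\xi(g^-)\longrightarrow IL_{-k}=U'\oplus\mathbb R(e-kh).$$
These two limits are transverse, and their common orthogonal is spanned by the vector $h-jf-ke$, on which $Q=1$.

We have $L_j^\perp=L_j\oplus\mathbb Re$. Define $\theta=\pm1$ by $\theta e\in W(L_+)$. Consider the element of $SO(4,3)$ that negates $e,f$ and fixes their orthogonal complement. It exchanges $L_+$ and $L_-$, so $\theta je\in W(L_j)$ for both $j$. As $h-jf\in L_j$, this determines the sign of the limiting neutral vector:
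$$\nu(g)\longrightarrow-\theta jk\,(h-jf-ke),\qquad\langle h,\nu(g)\rangle\longrightarrow\theta jk.$$

Since $u_0(g_\pm)=h$ and $\rho(g_+)^{-1}\nu(g_+g_-)=\nu(g_-g_+)$, we obtain
$$\alpha_{u_0}(g_+)\to\theta,\qquad\alpha_{u_0}(g_+g_-)=\langle h,\nu(g_+g_-)\rangle+\langle h,\nu(g_-g_+)\rangle\to-2\theta.$$
Fix a large $\kappa$. By Step 2, no cocycle of $\Delta$ has positive Margulis invariant on both $g_+$ and $g_+g_-$.

**Step 5: free subgroups.** The commutator subgroup of $\Delta$ is free of rank $2$ and has index $6$. So $\Delta$ has a finite-index free subgroup $\Gamma$ of any rank $r\ge2$, and $\rho|_\Gamma$ is Anosov.

Suppose that a cocycle $u$ of $\Gamma$ has $\alpha_u>0$ on $\Gamma\setminus\{1\}$. Choose a finite-index subgroup $\Gamma_0\subset\Gamma$ that is normal in $\Delta$. For $g\in\Delta$, the cocycle $u^g(\gamma)=\rho(g)^{-1}u(g\gamma g^{-1})$ of $\Gamma_0$ satisfies
$$\alpha_{u^g}(\gamma)=\alpha_u(g\gamma g^{-1})>0\qquad(\gamma\neq1).$$

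The sum of the $u^g$ over coset representatives defines a $\Delta/\Gamma_0$-invariant cohomology class. The restriction map
$$H^1(\Delta,V)\to H^1(\Gamma_0,V)^{\Delta/\Gamma_0}$$
is an isomorphism, so this class extends to $\Delta$. By homogeneity, the extension has positive Margulis invariant on every element of infinite order. This contradicts Step 4.

Replacing $u$ by $-u$ also excludes $\alpha_u<0$. By Lemma 2, $\rho|_\Gamma$ has no proper affine deformation.

**Step 6: higher dimensions.** Let $d=3+2m$. Choose a faithful convex cocompact representation $\Gamma\to SL_2(\mathbb R)$. Let $\psi$ be the resulting representation on $\mathbb R^{2,2}=\mathbb R^2\oplus(\mathbb R^2)^*$. Comparing singular values shows that
$$\rho'=\rho|_\Gamma\oplus\psi^{\oplus m}:\Gamma\to SO(d+1,d)$$
is Anosov.

For a line $\ell\subset\mathbb R^2$ with annihilator $\ell^0$, put $N_\ell=(\ell\oplus\ell^0)^{\oplus m}$. The attracting space of $\rho'(\gamma)$ has the form $\xi(\gamma^+)\oplus N_\ell$. For every maximal isotropic subspace $L\subset\mathbb R^{4,3}$,
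$$W(L\oplus N_\ell)=\pm W(L)+N_\ell.$$
By connectedness, the sign does not depend on $(L,\ell)$.

So, up to one global sign, the Margulis invariants of a $\rho'$-cocycle equal those of its $\mathbb R^{4,3}$-component. By Step 5 they are neither all positive nor all negative. By Lemma 2, $\rho'$ has no proper affine deformation. ∎
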